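\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\partial}

\title{Quantum-classical duality and completeness of the Bethe ansatz
for the $\delta$-interacting gas on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bethe ansatz is complete for $N$ particles with contact
interaction on a ring, for every symmetry type of the wave function and for both
signs of the coupling. This includes the multicomponent gas of Yang, Gaudin and
Sutherland and the attractive Lieb--Liniger gas. A set of momenta occurs in the
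spectrum if and only if a Lax matrix of the classical Ruijsenaars--Schneider model
built from it is unipotent. The resulting $N$ equations contain no spin rapidities
and have no spurious solutions, and each solution gives exactly one irreducible
multiplet. For repulsive coupling we show that the momenta are real and distinct,
and we label all states by integer quantum numbers without any string hypothesis.
\end{abstract}

\section{Introduction: quantum-classical duality}

The quantum-classical duality describes the spectrum of an inhomogeneous magnet as
the intersection of two Lagrangian submanifolds in the phase space of a classical
many-body system. On one of them the particles sit at the inhomogeneities. On the
other the Lax matrix has a prescribed spectrum. For Gaudin magnets without twist
this matrix is nilpotent, and the proof is an identity for its characteristic
polynomial; see \cite{VZZ} for the classical root systems and \cite{GZZ,MTV1} for
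type A.

We start with the case needed below. On the quantum side, let $M$ be a unitary
representation of $S_N$, let $P_{jl}$ be the transpositions acting in $M$, and let
$c\neq0$ be real. The \underline{XXX chain} with inhomogeneities $k_1,\dots,k_N$ has
the commuting Hamiltonians
\begin{equation}\label{Z}
Z_j(k)=R_{j,j-1}\cdots R_{j1}\,R_{jN}\cdots R_{j,j+1},\qquad
R_{jl}=\frac{k_j-k_l-icP_{jl}}{k_j-k_l+ic}.
\end{equation}
On the classical side we have the rational \underline{Ruijsenaars--Schneider model}
\cite{RS} with coordinates $k_j$, momenta $p_j$ and Lax matrix
\begin{equation}\label{Lax}
\cL_{jl}=\frac{ic\,e^{p_j}}{k_l-k_j+ic}\prod_{m\neq j}\frac{k_j-k_m-ic}{k_j-k_m}.
\end{equation}
The duality \cite{GZZ} says that if the $e^{-p_j}$ are joint eigenvalues of the
$Z_j(k)$, then all eigenvalues of $\cL$ are equal to $1$.

Now consider $N$ particles on a ring of length $L$ with the Hamiltonian
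\begin{equation}\label{H}
H=-\sum_{j=1}^N\p_j^2+2c\sum_{j<l}\delta(x_j-x_l).
\end{equation}
The Bethe ansatz for (\ref{H}) was found by Lieb and Liniger \cite{LL} for bosons,
by Gaudin \cite{Ga} and Yang \cite{Ya} for spin-$\frac12$ fermions, and by Sutherland
\cite{Su} for any number of components. Yang showed that a superposition of plane
waves with distinct momenta $k_j$ is periodic if its amplitude $A\in M$ satisfies
\begin{equation}\label{Yang}
e^{iLk_j}Z_j(k)A=A,\qquad j=1,\dots,N.
\end{equation}
Here the inhomogeneities are themselves unknown. This suggests keeping the second
Lagrangian submanifold and replacing the first one by $p_j=iLk_j$. The condition
$\det(z-\cL)=(z-1)^N$ then reads
\begin{equation}\label{main}
\cI_r(k):=\sum_{|J|=r}\ \prod_{j\in J}e^{iLk_j}
\prod_{j\in J,\ m\notin J}\frac{k_j-k_m-ic}{k_j-k_m}=\binom Nr,
\qquad r=1,\dots,N,
\end{equation}
where $J$ runs over subsets of $\{1,\dots,N\}$. The $\cI_r$ are entire symmetric
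functions, so (\ref{main}) also makes sense for coinciding momenta.

{\bf The purpose of the paper} is to prove that the solutions of (\ref{main}) give
all eigenstates of (\ref{H}) and nothing else. This settles the completeness problem
for the $\delta$-interacting gas on a ring.

Completeness was known in the following cases. For repulsive bosons, Yang and Yang
\cite{YY} proved existence and uniqueness of the solution with given quantum
numbers, and Dorlas \cite{Do} proved that the wave functions form a basis. Emsiz
\cite{Em} extended this to scalar repulsive systems on Weyl alcoves. On the infinite
line, the Plancherel theorem for both signs of $c$ is in \cite{HO}. The work closest
to ours is that of Emsiz, Opdam and Stokman \cite{EOS}. They found that the
vector-valued problem on a ring is governed by the trigonometric Cherednik algebra
at the critical level, and they derived the Bethe equations from it. To our
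knowledge, completeness on a ring had not been proved for the multicomponent gas
with either sign of $c$, nor for attractive bosons. In both cases the Bethe
equations have complex solutions, for the spin rapidities or for the momenta, and
the convexity argument of \cite{YY}, on which \cite{Do} relies, does not apply to
them.

Besides the duality, we borrow the use of the Cherednik algebra from \cite{EOS} and
its representation theory from \cite{EG,Go,Be}. Our method of images is a version of
the reflection constructions of \cite{GS,TW}. Using self-adjointness to control the
multiplicities of an intersection is an idea of Mukhin, Tarasov and Varchenko
\cite{MTV2}.

The paper is organized as follows. Section 2 treats the classical model and its
operator realization. Section 3 defines the quantum problem. The main theorem is
stated and proved in Section 4. Section 5 is devoted to the repulsive gas, and
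Section 6 contains concluding remarks. The analytic part of the proof is in the
appendix.

\section{Ruijsenaars--Schneider model and the Cherednik algebra}

Throughout, $N\geq2$ and $\eta=ic\neq0$. The principal minors of (\ref{Lax}) are
Cauchy determinants. For $p_j=iLk_j$ they give
\begin{equation}\label{char}
\det(z-\cL(k))=z^N+\sum_{r=1}^N(-1)^r\,\cI_r(k)\,z^{N-r}.
\end{equation}
Thus the $\cI_r$ are the classical integrals of motion restricted to $p_j=iLk_j$.

\paragraph{Operator realization.}
Let $\widetilde W=S_N\ltimes(L\Z)^N$ act on $\R^N$. It is generated by the adjacent
transpositions $s_1,\dots,s_{N-1}$ and by
$$\omega(x)=(x_2,\dots,x_N,x_1+L).$$
Its defining relations are those of $S_N$, together with
$\omega s_{a+1}\omega^{-1}=s_a$ for $a\leq N-2$ and $\omega^2s_1\omega^{-2}=s_{N-1}$.

Let $\cO$ be the ring of entire functions of $y_1,\dots,y_N$, and let $\sigma_a$
exchange $y_a$ and $y_{a+1}$. Put
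\begin{equation}\label{ops}
\hat s_a=\sigma_a+\eta\,\frac{1-\sigma_a}{y_a-y_{a+1}},\qquad
(\hat\omega\phi)(y)=\Theta(y_N)\,\phi(y_N,y_1,\dots,y_{N-1}),\qquad
\Theta(y)=e^{iLy}.
\end{equation}
The $\hat s_a$ give the standard action of $S_N$ from the theory of the degenerate
affine Hecke algebra. They satisfy $\hat s_ay_a=y_{a+1}\hat s_a+\eta$ and commute with
$y_j$ for $j\neq a,a+1$. The relations involving $\hat\omega$ are immediate. So
$\widetilde W$ acts on $\cO$, and this action is linear over symmetric functions.

Denote by $\hat s_{jl}$ the action of a transposition and by $X_j$ that of the
translation by $Le_j$. In particular, $X_N=\hat\omega\hat s_1\cdots\hat s_{N-1}$. Put
$D_N=X_N^{-1}y_N$ and $D_j=\hat s_{jN}D_N\hat s_{jN}$. The next lemma is the known
relation between the trigonometric and rational Cherednik algebras \cite{Sz}.

\medskip\noindent{\bf Lemma 1.} {\em The group $S_N$ permutes the $X_j$ and the $D_j$, and}
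\begin{equation}\label{Cher}
\begin{gathered}
{[X_j,X_l]=[D_j,D_l]=0,}\\
[D_j,X_l]=-\eta\hat s_{jl}\quad(j\neq l),\qquad
[D_j,X_j]=\eta\sum_{l\neq j}\hat s_{jl}.
\end{gathered}
\end{equation}

\noindent{\em Proof.} The operator $D_N$ commutes with $S_{N-1}$, which gives the
first claim. Moving $y_j$ through $X_N$ and using $\hat\omega y_{j+1}=y_j\hat\omega$,
we get $[y_j,X_N]=-\eta X_N\hat s_{jN}$ for $j<N$. Since $y_1+\dots+y_N$ commutes with
$X_N$, the formula for $[D_N,X_N]$ follows.

Let $s=\hat s_{N-1}$, so that $sy_Ns=y_{N-1}-\eta s$. Conjugation by $s$ gives
$[y_N,X_{N-1}]=-\eta X_Ns$, which is the formula for $[D_N,X_{N-1}]$. Finally,
$$X_{N-1}X_N\,D_ND_{N-1}=(y_N+\eta s)(y_{N-1}-\eta s)=y_{N-1}y_N .$$
This commutes with $s$, so $D_ND_{N-1}=D_{N-1}D_N$. The other relations are obtained
by conjugation. $\blacksquare$

\paragraph{Multiplicity one.}
Let $k\in\C^N/S_N$ be an unordered tuple, with repetitions allowed. Let
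$\mathfrak m_k$ be the ideal of symmetric polynomials vanishing at $k$. Put
$$V_k=\cO/\mathfrak m_k\cO,\qquad \xi_j=X_j-1,\qquad
\overline V_k=V_k\Big/\sum_j\xi_jV_k .$$
The space $V_k$ has dimension $N!$, and $\overline V_k$ is a representation of $S_N$.
The following lemma can be extracted from \cite{EG,Go,Be}. We give a direct proof.

\medskip\noindent{\bf Lemma 2.} {\em The representation $\overline V_k$ is zero or
irreducible. This remains true if $\Theta$ in (\ref{ops}) is any entire function
without zeros.}

\medskip\noindent{\em Proof.} The form of $\Theta$ was not used above. Let $\mathsf H$
be the algebra generated by $S_N$, $\xi_j$, $D_j$ with the relations of Lemma 1. It is
graded by $\deg D_j=1$, $\deg\xi_j=-1$.

Consider a finite-dimensional $\mathsf H$-module. Any permutation $w\neq1$ can be
written as $w's_{jl}$ with $w'(l)=l$. As $w'$ commutes with $\xi_l$, we have
$\eta\,{\rm tr}\,w=-{\rm tr}\,(w'[D_j,\xi_l])=0$. So the module is a multiple of the
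regular representation of $S_N$. In particular, every $\mathsf H$-module of dimension
$N!$ is simple, and it is the regular representation.

The dual space $S=V_k^*$ is such a module, with $\eta$ replaced by $-\eta$. The joint
kernel $S^\xi$ of the $\xi_j$ is dual to $\overline V_k$. Suppose that $U\subset S^\xi$ is
an irreducible representation of $S_N$. Let $S_{\leq m}$ be the result of applying to
$U$ all polynomials of degree $\leq m$ in the $D_j$. By (\ref{Cher}),
$\xi_jS_{\leq m}\subset S_{\leq m-1}$. The union of the $S_{\leq m}$ is a submodule, so it
equals $S$. The associated graded module ${\rm gr}\,S$ has dimension $N!$ and is again
simple.

If some $v\in S^\xi$ were not in $U=S_{\leq0}$, its leading term would be a nonzero
element of ${\rm gr}\,S$ of positive degree killed by all $\xi_j$. It would generate a
submodule lying in positive degrees, which is impossible. Hence $S^\xi=U$.
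$\blacksquare$

\section{The $\delta$-interacting gas on a ring}

We define $H$ on $L^2((\R/L\Z)^N)$ by its quadratic form on the Sobolev space $H^1$.
It is self-adjoint and bounded below, and its resolvent is compact.

For a unitary representation $M$ of $S_N$, let $\cH_M$ be the space of $M$-valued
$L^2$ functions with $\Psi(wx)=w\Psi(x)$ for $w\in S_N$. For the irreducible
representation $M_\lambda$ we write $\cH_\lambda$. Then
$$L^2((\R/L\Z)^N)=\bigoplus_\lambda\cH_\lambda\otimes M_\lambda^* .$$
The space of states of any mixture of bosons and fermions with Hamiltonian (\ref{H})
is a sum of copies of the $\cH_\lambda$. Spinless bosons correspond to $\lambda=(N)$.
Spin-$\frac12$ fermions with total spin $\frac N2-m$ correspond to
$\lambda=(2^m,1^{N-2m})$.

A function in $\cH_M$ is determined by its restriction $F$ to the alcove
$$\cA=\{x_1<x_2<\dots<x_N<x_1+L\}.$$
Put $P_a=P_{a,a+1}$, $d_a=\p_{a+1}-\p_a$ and $\bar\omega=P_{N-1}\cdots P_1$. Then
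\begin{equation}\label{per}
F(\omega x)=\bar\omega F(x).
\end{equation}
Suppose that $F$ is smooth on the closed alcove. By Green's formula, it belongs to the
domain of $H$ if and only if
\begin{equation}\label{bc}
(1+P_a)\,d_aF=2cF\quad\hbox{on the wall } x_a=x_{a+1},\qquad a=1,\dots,N-1,
\end{equation}
and in that case $HF=-\Delta F$. Since $c\neq0$, condition (\ref{bc}) contains the
continuity condition $P_aF=F$ on the wall. The condition on the last wall
$x_N=x_1+L$ follows from (\ref{per}).

\paragraph{Bethe functions.}
A \underline{Bethe function} with momenta $k\in\C^N/S_N$ is a nonzero solution of
(\ref{per}) and (\ref{bc}) such that
\begin{equation}\label{hol}
h(-i\p)F=h(k)F\quad\hbox{in }\cA\quad\hbox{for all symmetric polynomials } h .
\end{equation}
It has type $\lambda$ if $M=M_\lambda$. It is an eigenfunction of $H$ with energy
$\sum k_j^2$. The solutions of (\ref{hol}) are exactly the functions \cite{St}
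\begin{equation}\label{ell}
F(x)=\ell(e_x),\qquad e_x(y)=e^{i(x,y)},\qquad \ell:V_k\to M\ \hbox{ linear}.
\end{equation}
For distinct momenta this is the usual sum of $N!$ plane waves. For coinciding
momenta the amplitudes are polynomials in $x$.

\medskip\noindent{\bf Lemma 3.} {\em The function (\ref{ell}) satisfies (\ref{per})
and (\ref{bc}) if and only if $\ell\hat s_a=P_a\ell$ and
$\ell\hat\omega=\bar\omega\ell$. So the $M$-valued Bethe functions with momenta $k$ are
the nonzero elements of ${\rm Hom}_{S_N}(\overline V_k,M)$.}

\medskip\noindent{\em Proof.} We have $e_{\omega x}=\hat\omega e_x$, and the $e_x$ span
$V_k$. This takes care of (\ref{per}).

Put $u=y_a-y_{a+1}$. The $e_x$ with $x$ on the $a$-th wall span the image in $V_k$ of
the polynomials in $y_a+y_{a+1}$ and $y_j$, $j\neq a,a+1$. This image contains $u^2$,
because $\sum y_j^2$ is constant in $V_k$. So it is the image of all
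$\sigma_a$-invariant functions, and (\ref{bc}) means that
$$(1+P_a)\,\ell(u\phi)=2\eta\,\ell(\phi)\qquad\hbox{whenever }\sigma_a\phi=\phi .$$
For such $\phi$ we have $\hat s_a\phi=\phi$ and $\hat s_a(u\phi)=-u\phi+2\eta\phi$.
Every function is a sum $\phi+u\phi'$ with invariant $\phi,\phi'$. Hence the condition
is equivalent to $\ell\hat s_a=P_a\ell$.

Thus $\ell$ is a map of $\widetilde W$-modules, with the translations acting trivially
on $M$. $\blacksquare$

\medskip
The analytic input is the following statement. It is proved in the appendix.

\medskip\noindent{\bf Proposition.} {\em Let $h$ be a real symmetric polynomial. The
differential operator $h(-i\p)$, applied inside $\cA$, preserves each eigenspace of
$H$ in $\cH_M$ and is self-adjoint on it.}

\section{Statement of duality}

Let $\Sigma\subset\C^N/S_N$ be the set of solutions of (\ref{main}).

\medskip\noindent{\bf Theorem 1.} {\em Let $c\neq0$ be real and $L>0$.
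\begin{itemize}
\item[(i)] If $k\notin\Sigma$, there is no Bethe function with momenta $k$. If
$k\in\Sigma$, a Bethe function $F_k$ with momenta $k$ exists for exactly one type
$\lambda=\lambda(k)$, and it is unique up to a factor.
\item[(ii)] For each $\lambda$, the functions $F_k$ with $\lambda(k)=\lambda$ form an
orthogonal basis of $\cH_\lambda$.
\item[(iii)] Each $k\in\Sigma$ is invariant under complex conjugation and is an isolated
point of $\Sigma$. Its multiplicity as a solution of (\ref{main}) in $\C^N/S_N$ equals
$\dim M_{\lambda(k)}$.
\end{itemize}}

Thus the intersection points of the two Lagrangian submanifolds, counted with
multiplicities, enumerate the eigenstates of $N$ distinguishable particles.

\paragraph{The determinant identity.}
The link between Sections 2 and 3 is the following identity of operators in $V_k$:
\begin{equation}\label{det}
\prod_{j=1}^N(z-X_j)=\det\big(z-\cL(k)\big).
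\end{equation}
The right-hand side is the scalar (\ref{char}). It is defined by continuity when some
momenta coincide.

To prove (\ref{det}), let $E_r$ be the $r$-th elementary symmetric polynomial of the
$X_j$. By (\ref{Cher}) and the Leibniz rule, any polynomial $f(X)$ satisfies
$$[D_j,f]=\eta\sum_{l\neq j}\frac{f-f^{(jl)}}{X_j-X_l}\,\hat s_{jl},$$
where $f^{(jl)}$ is $f$ with $X_j$ and $X_l$ exchanged. So $E_r$ commutes with the
$D_j$ and with $S_N$. It then commutes with $y_N=X_ND_N$, and hence with all $y_j$.
Therefore $E_r$ acts as multiplication by the function $E_r\cdot1$.

We compute this function with the standard factorization formula
\begin{equation}\label{sym}
\sum_{w\in S_N}\hat w\phi=\sum_{w\in S_N}w\Big(\phi\prod_{a<b}\frac{y_a-y_b+\eta}{y_a-y_b}\Big).
\end{equation}
(The left-hand side is a symmetric function for all $\phi$, so it has the form
$\sum_w w(\phi g)$. The coefficient of the longest permutation determines $g$.)
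The product $X_{N-r+1}\cdots X_N$ lies in $\hat\omega^rS_N$. So it maps $1$ to
$\phi=\exp iL(y_{N-r+1}+\dots+y_N)$, and
$$E_r\cdot1=\frac1{r!\,(N-r)!}\sum_{w\in S_N}\hat w\phi .$$
In (\ref{sym}), sum first over $S_{N-r}\times S_r$. By (\ref{sym}) for the constant
function, the factors inside the two groups of variables sum to $r!\,(N-r)!$. What
remains is $E_r\cdot1=\cI_r(y)$. This shows that $\cI_r$ is entire, and it proves
(\ref{det}).

\paragraph{Example.}
Let $N=2$, $u=k_1-k_2\neq0$ and $t=e^{iLk_1}$. Equations (\ref{main}) are
$$e^{iL(k_1+k_2)}=1,\qquad (t-1)\big((u-ic)t-(u+ic)\big)=0 .$$
The first factor gives the antisymmetric states, which are free. The second factor is
the Lieb--Liniger equation.

For $k_1=k_2=K$ the equations become $e^{2iLK}=1$ and $e^{iLK}(2+cL)=2$. They are
solvable only if $cL=-4$ and $e^{iLK}=-1$. In that case there is indeed a bosonic
eigenfunction
$$F=e^{iK(x_1+x_2)}\,(x_2-x_1-L/2),$$
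which is not a sum of plane waves. So coinciding momenta have to be admitted when $c<0$.

\paragraph{Proof of duality.}
(i) All $X_j$ act as $1$ on $\overline V_k$. If $\overline V_k\neq0$, then (\ref{det})
gives $k\in\Sigma$. Conversely, let $k\in\Sigma$. Then (\ref{det}) shows that the
commuting operators $\xi_j$ are nilpotent on $V_k$, so $\overline V_k\neq0$. By Lemma 2,
$\overline V_k\cong M_\lambda$ for one $\lambda$. Now apply Lemma 3 and Schur's lemma.

(ii) The eigenspaces of $H$ are finite-dimensional and span $\cH_\lambda$. By the
Proposition, each of them has an orthogonal basis of joint eigenfunctions of the
commuting operators $h(-i\p)$. Such an eigenfunction satisfies (\ref{hol}) for some
$k$, so it is smooth on the closed alcove. Being in the domain of $H$, it satisfies
(\ref{bc}). Hence it is a Bethe function, and (i) applies. Functions with different $k$
are orthogonal, because they have different eigenvalues under $H$ or under some $h(-i\p)$.

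(iii) The eigenvalues $h(k)$ are real for real $h$, so $\bar k=k$ in $\C^N/S_N$. Since
the spectrum of $H$ is discrete, (i) and (ii) show that a bounded set contains finitely
many points of $\Sigma$.

Let $\mu$ be the multiplicity of $k$, and let $\hat\cO_k$ be the completed local ring of
$\C^N/S_N$ at $k$. The functions $\cI_r-\binom Nr$ form a system of parameters of this
regular local ring. By the equality $E_r=\cI_r(y)$, they generate a subring
$\Lambda\cong\C[[\xi]]^{S_N}$. The ring $\hat\cO_k$ is free of rank $\mu$ over $\Lambda$.

The completion $\hat V$ of $\cO$ with respect to $\mathfrak m_k$ is free of rank $N!$
over $\hat\cO_k$. So it is free of rank $N!\,\mu$ over $\Lambda$. It is therefore a
finitely generated $\C[[\xi]]$-module of depth $N$. Such a module is free, and its rank
must be $\mu$. Thus
$$M=\hat V\Big/\sum_j\xi_j\hat V$$
has dimension $\mu$. It remains to show that $M=\overline V_k$, that is, that
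$\mathfrak m_kM=0$.

Let $\ell:\hat V\to M$ be the projection, and put $F(x)=\ell(e_x)$. As in Lemma 3, $F$
and all $h(-i\p)F$ satisfy (\ref{per}) and (\ref{bc}). A power of $\mathfrak m_k$ kills
$M$. So $F$ is a generalized eigenvector of $H$ and of all $h(-i\p)$. Since $H$ is
self-adjoint, $F$ is an eigenvector of $H$. By the Proposition, it then satisfies
(\ref{hol}). Hence $\mathfrak m_kM=0$. $\blacksquare$

\medskip
For bosons the result takes the classical form. Put $q(u)=\prod_j(u-k_j)$.

\medskip\noindent{\bf Corollary 1.} {\em For either sign of $c$, the Bose gas has an
orthogonal eigenbasis labelled by the monic polynomials $q$ of degree $N$ for which
\begin{equation}\label{LL}
\frac{e^{iLu}q(u-ic)+q(u+ic)}{q(u)}\quad\hbox{is entire}.
\end{equation}}

For simple roots, (\ref{LL}) is the system of Lieb--Liniger equations.

\medskip\noindent{\em Proof.} The representation $V_k$ is regular, so it has one
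invariant functional up to a factor, namely $\ell(\phi)=(\sum_w\hat w\phi)(k)$. By
Lemma 3, we have $\lambda(k)=(N)$ if and only if $\ell\hat\omega=\ell$.

Both functionals are invariant under $\hat s_2,\dots,\hat s_{N-1}$. So it suffices to
compare them on functions symmetric in $y_2,\dots,y_N$. In $V_k$ these reduce to
functions $\phi(y_1)$. By (\ref{sym}),
$$\ell\big(\phi(y_1)\big)-\ell\big(\hat\omega\phi(y_1)\big)=\frac{(N-1)!}{2\pi i\,\eta}
\oint\phi(u)\,\frac{q(u+\eta)+e^{iLu}q(u-\eta)}{q(u)}\,du ,$$
where the contour encloses all $k_j$. This holds for distinct momenta, and hence for
all $k$ by continuity. It vanishes for all $\phi$ exactly when (\ref{LL}) holds.
$\blacksquare$

\section{Repulsive gas: quantum numbers}

Let $\cC=\{k_1<\dots<k_N\}\subset\R^N$. For real $k$ the operators (\ref{Z}) are unitary.

\medskip\noindent{\bf Theorem 2.} {\em Let $c>0$, and fix $\lambda$.
\begin{itemize}
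\item[(i)] Every $k\in\Sigma$ consists of distinct real numbers. So Yang's wave
functions, given by the solutions of (\ref{Yang}) with $k\in\cC$, are complete.
\item[(ii)] For $k\in\cC$ the $Z_j(k)$ have simple joint spectrum in $M_\lambda$. Write
it as $e^{i\varphi_j^T(k)}$, $T=1,\dots,\dim M_\lambda$, where the $\varphi_j^T$ are
analytic and tend to $0$ when all gaps $k_{j+1}-k_j$ tend to infinity. For each $T$
there is a set $D(T)\subset\{1,\dots,N-1\}$, independent of $c$ and $L$, with the
following property. For $n\in\Z^N$ the system
\begin{equation}\label{log}
Lk_j+\varphi_j^T(k)=2\pi n_j,\qquad j=1,\dots,N,
\end{equation}
has a solution in $\cC$ if and only if
\begin{equation}\label{adm}
n_1\leq\dots\leq n_N\quad\hbox{and}\quad n_j<n_{j+1}\ \hbox{ for }\ j\in D(T).
\end{equation}
The solution is unique. The pairs $(T,n)$ satisfying (\ref{adm}) label the basis of
$\cH_\lambda$ from Theorem 1.
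\item[(iii)] As $c\to0$, the solution tends to $2\pi n/L$. The number of $T$ allowed for
a given weakly increasing $n$ is the number of semistandard tableaux of shape
$\lambda$ with entries $n_1,\dots,n_N$.
\end{itemize}}

\paragraph{Proof of (i).}
View $\ell$ in (\ref{ell}) as an $M$-valued distribution in $y$. It is a sum of
distributions $\ell_\kappa$ supported at the orderings $\kappa$ of $k$. Put
$u=y_a-y_{a+1}$ and apply $\ell\hat s_a=P_a\ell$ to $u\phi$. This gives
\begin{equation}\label{exch}
(u+ic)\,\sigma_a\ell=(uP_a-ic)\,\ell .
\end{equation}
Use (\ref{exch}) to move the $j$-th variable to the last place. Then use
$\ell\hat\omega=\bar\omega\ell$ to put it in the first place, and use (\ref{exch})
again to bring it back. The result is
\begin{equation}\label{U}
U_j(y)\,\ell_\kappa=\ell_\kappa,\qquad U_j(y)=e^{iLy_j}Z_j(y),
\end{equation}
provided that $\kappa_j-\kappa_l\neq-ic$ for all $l$.

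Take $\kappa$ with $\ell_\kappa\neq0$, and take $j$ with ${\rm Im}\,\kappa_j$ maximal.
Then (\ref{U}) holds, and its terms of highest order show that $U_j(\kappa)$ has the
eigenvalue $1$. Each $R_{jl}$ is a normal operator with eigenvalues among $1$ and
$(\kappa_j-\kappa_l-ic)/(\kappa_j-\kappa_l+ic)$. So it is a contraction, and
$1\leq e^{-L\,{\rm Im}\,\kappa_j}$. Thus no momentum lies in the upper half-plane. Since
$\bar k=k$, all momenta are real.

For real $y$, differentiation of (\ref{Z}) gives
\begin{equation}\label{B}
-iZ_j^{-1}\frac{\p Z_j}{\p y_l}=-B_{jl}\quad(l\neq j),\qquad
-iZ_j^{-1}\frac{\p Z_j}{\p y_j}=\sum_{l\neq j}B_{jl}.
\end{equation}
Here $B_{jl}$ is unitarily conjugate to $c(1+P_{jl})/((y_j-y_l)^2+c^2)$. In particular,
$B_{jl}\geq0$.

Suppose that two momenta coincide. For real momenta both factors in (\ref{exch}) are
invertible, so all $\ell_\kappa$ are nonzero. Take $\kappa$ with $\kappa_1=\kappa_2$.
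Multiplication by $\sigma_1$-invariant polynomials preserves (\ref{U}) and relation
(\ref{exch}) with $a=1$. So we may replace $\ell_\kappa$ by a nonzero multiple that is
killed by all such polynomials vanishing at $\kappa$. This multiple has the form
$$\phi\mapsto v_0\,\phi(\kappa)+v_1\,\p\phi(\kappa),\qquad \p=\p_{y_1}-\p_{y_2}.$$
If $v_1=0$, then (\ref{exch}) gives $v_0=-v_0$. Hence $v_1\neq0$. By (\ref{U}), at the
point $\kappa$ we have
$$U_1v_1=v_1,\qquad (U_1-1)v_0+(\p U_1)v_1=0 .$$
Since $U_1$ is unitary, this implies $\langle v_1,U_1^{-1}(\p U_1)v_1\rangle=0$. But
(\ref{B}) gives $-iU_1^{-1}\p U_1\geq L$, a contradiction.

For distinct real momenta, $\ell_\kappa=A_\kappa\delta_\kappa$. Relation (\ref{exch})
expresses all the amplitudes through one of them, consistently by the Yang--Baxter
equation. The periodicity condition is then equivalent to (\ref{Yang}), as in
\cite{Ya}. $\blacksquare$

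\paragraph{Proof of (ii).}
Fix $k\in\cC$ and nonzero numbers $\theta_j$. Choose an entire $\Theta$ without zeros
such that $\Theta(k_j)=\theta_j$. As above, the solutions of $\theta_jZ_jA=A$ in
$M_\lambda$ correspond to ${\rm Hom}_{S_N}(\overline V_k,M_\lambda)$. By Lemma 2 this
space has dimension at most one. So the joint spectrum is simple.

Since $\cC$ is convex, the phases $\varphi_j=\varphi_j^T$ are globally defined and
analytic. They can be normalized as stated, because $Z_j\to1$ when all gaps are large.
They depend only on $k/c$. By (\ref{B}),
\begin{equation}\label{mono}
-\frac{2c}{(k_j-k_l)^2+c^2}\leq\frac{\p\varphi_j}{\p k_l}\leq0\quad(l\neq j),\qquad
\sum_{l=1}^N\frac{\p\varphi_j}{\p k_l}=0 .
\end{equation}
In particular, the phases extend continuously to the closure $\overline\cC$.

On the wall $k_j=k_{j+1}$ we have $R_{j,j+1}=R_{j+1,j}=-P_j$, which gives $Z_j=Z_{j+1}$.
So on this wall $\varphi_j-\varphi_{j+1}=2\pi\epsilon_j$ with a constant integer
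$\epsilon_j$. Start at a point of the wall where all other gaps are large, and open
the $j$-th gap by raising $k_{j+1},\dots,k_N$ together. By (\ref{mono}), $\varphi_j$
decreases and $\varphi_{j+1}$ increases, each by at most $\pi+o(1)$. Both end up close
to $0$. Hence $\epsilon_j\in\{0,1\}$. Put $D(T)=\{j:\epsilon_j=0\}$.

Consider the map $\Gamma(k)=Lk+\varphi(k)$. Its Jacobian matrix is strictly diagonally
dominant, so $\Gamma$ is open on $\cC$. Given $k$ and $k'$, integrate (\ref{mono}) along
the segment between them, for the index $j$ with the largest $|k_j-k_j'|$. This gives
\begin{equation}\label{expand}
\|\Gamma(k)-\Gamma(k')\|_\infty\geq L\,\|k-k'\|_\infty .
\end{equation}
So $\Gamma$ is injective and $\Gamma(\overline\cC)$ is closed.

Opening the $j$-th gap as above strictly increases $\Gamma_{j+1}-\Gamma_j$. Therefore
$\Gamma$ maps $\cC$ into the convex open set
$$\cC_T=\{\gamma:\ \gamma_{j+1}-\gamma_j>-2\pi\epsilon_j\ \hbox{ for all } j\}.$$
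It maps the boundary of $\cC$ into the boundary of $\cC_T$. Hence $\Gamma(\cC)$ is both
open and closed in $\cC_T$, and $\Gamma:\cC\to\cC_T$ is a bijection. The condition
$2\pi n\in\cC_T$ is (\ref{adm}), and (\ref{log}) is the logarithm of (\ref{Yang}).
$\blacksquare$

\paragraph{Proof of (iii).}
Let $k$ solve (\ref{log}). Fix $\delta>0$ and put $Lk_j'=2\pi n_j+j\delta$. The gaps of
$k'$ are at least $\delta/L$, so $\varphi(k')\to0$ as $c\to0$, uniformly in $n$. By
(\ref{expand}), $L\|k-k'\|_\infty\leq N\delta+o(1)$. As $\delta$ is arbitrary,
$k\to2\pi n/L$ uniformly in $n$.

The operator $H$ tends to the free Hamiltonian in the norm resolvent sense. Take the
normalized $F_k$ whose energies tend to a given free eigenvalue. Along a subsequence
they converge to an orthonormal basis of the free eigenspace. The limit of a function
labelled by $n$ satisfies (\ref{hol}) with momenta $2\pi n/L$.

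So the number of allowed $T$ is the dimension of the space of free states in
$\cH_\lambda$ with these momenta. This is the dimension of the invariants of the
stabilizer of $n$ in $M_\lambda$. By Young's rule it is the stated number of tableaux.
$\blacksquare$

\medskip
For spin-$\frac12$ fermions we obtain the nested equations of Gaudin and Yang in
polynomial form.

\medskip\noindent{\bf Corollary 2.} {\em Let $c>0$ and $\lambda=(2^m,1^{N-2m})$. For
every basis function $F_k\in\cH_\lambda$ there is a monic polynomial $Q$ of degree $m$
such that
$$e^{iLk_j}\,Q\big(k_j-\tfrac{ic}2\big)=Q\big(k_j+\tfrac{ic}2\big),\qquad j=1,\dots,N,$$
and $Q(u)$ divides $q(u+\frac{ic}2)Q(u-ic)+q(u-\frac{ic}2)Q(u+ic)$.}

\medskip\noindent{\em Proof.} Realize $M_\lambda$ as the highest weight vectors of spin
$\frac N2-m$ in $(\C^2)^{\otimes N}$, with $P_{jl}=-{\bf P}_{jl}$, where ${\bf P}_{jl}$
permutes the tensor factors. The transfer matrix
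$${\bf t}(u)={\rm tr}_0\,(u-k_N+ic{\bf P}_{0N})\cdots(u-k_1+ic{\bf P}_{01})$$
has leading term $2u^N$, and ${\bf t}(k_j)=q(k_j+ic)Z_j$. So the amplitude $A$ is an
eigenvector of ${\bf t}(u)$. Let $t(u)$ be its eigenvalue.

For generic inhomogeneities the algebraic Bethe ansatz is complete \cite{TV,MTV3}.
That is, every eigenvalue on these highest weight vectors satisfies Baxter's equation
$$t\big(u-\tfrac{ic}2\big)Q(u)=q\big(u+\tfrac{ic}2\big)Q(u-ic)+q\big(u-\tfrac{ic}2\big)Q(u+ic)$$
with a polynomial $Q$ of degree $m$. Normalize the coefficient vector of $Q$ to unit
length and pass to the limit. This gives a nonzero solution of degree $m'\leq m$ at our
point $k$. The coefficient of $u^{N-2}$ in $t$ determines $m'(N+1-m')$, so $m'=m$. Now
put $u=k_j+\frac{ic}2$ and use (\ref{Yang}). $\blacksquare$

\section{Conclusion}

We have shown that the eigenstates of the $\delta$-interacting gas on a ring correspond
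to the points where the Lagrangian submanifold $p_j=iLk_j$ meets the set of unipotent
Ruijsenaars--Schneider Lax matrices. The correspondence holds for all symmetry types
at once and for both signs of the coupling. It proves completeness of the Bethe
ansatz without any information about the positions of the spin rapidities.

Several questions remain. For $c<0$ we have no analogue of the quantum numbers of
Theorem 2. We make no claim about strings, or about the thermodynamic limit of
(\ref{log}). It would also be natural to treat the gas in a box, where the root
systems of \cite{VZZ} should appear. Lemma 2 uses properties special to $S_N$, so that
case needs an additional argument.

\section*{Appendix: proof of the Proposition}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

The idea is to express the wave equation for $H$ through the free wave equation by
the method of images.

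Number the walls of $\cA$ by $a=1,\dots,N$, the last one being $x_N=x_1+L$. Let $s_a$
be the reflection in the $a$-th wall. Define $P_a$ and $d_a$ as before, with indices
taken modulo $N$. For an $M$-valued function $f$ on $\R^N$ put $s_af=f\circ s_a$ and
$\Omega f=\bar\omega f\circ\omega^{-1}$. We call a smooth function $f$
{\em reflecting} if
\begin{equation}\label{refl}
\Omega f=f,\qquad (d_a-c)f=(P_ad_a+c)\,s_af\quad\hbox{on }\R^N\ \hbox{ for all } a .
\end{equation}
On the $a$-th wall we have $s_af=f$ and $d_as_af=-d_af$. So the restriction of a
reflecting function to $\cA$ satisfies (\ref{per}) and (\ref{bc}).

For $g\in C_c^\infty(\cA;M)$ put $\tilde g=\sum_{n\in\Z}\Omega^ng$. These functions are
dense in $\cH_M$.

\medskip\noindent{\bf Lemma 4.} {\em There is a linear map $g\mapsto\mathcal Eg$ into
reflecting functions such that $\mathcal Eg=\tilde g$ on $\cA$. It commutes with
$h(-i\p)$ for all symmetric $h$.}

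\medskip\noindent{\em Proof.} For $w\in\widetilde W$, consider the hyperplanes
$x_j-x_l\in L\Z$ that separate $\cA$ from $w\cA$. Their number is the length of $w$.
Each of them has a normal $\alpha=\pm(e_j-e_l)$ directed towards $w\cA$. Let $K_w$ be
the convex cone spanned by these normals. We have
\begin{equation}\label{cone}
(x-x',\alpha)>0\qquad\hbox{for }x\in w\cA,\ \ x'\in\cA .
\end{equation}
In particular, $K_w$ contains no line.

Define functions $g_w$ by $g_1=g$, by $g_{\omega^{\pm1}w}=\Omega^{\pm1}g_w$, and, when
$s_aw$ is longer than $w$, by
\begin{equation}\label{rec}
\begin{gathered}
g_{s_aw}=(d_a-c)^{-1}(P_ad_a+c)\,s_ag_w,\\
(d_a-c)^{-1}f(x)=-\int_0^\infty e^{-ct}f\big(x+t(e_{a+1}-e_a)\big)\,dt .
\end{gathered}
\end{equation}
In this case $K_{s_aw}$ is spanned by $s_aK_w$ and $e_a-e_{a+1}$. By induction,
$${\rm supp}\,g_w\subset w({\rm supp}\,g)+K_w .$$
Since the cones contain no line, the integrand in (\ref{rec}) vanishes for large $t$,
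locally uniformly in $x$. So $g_w$ is smooth, for either sign of $c$.

The result does not depend on the reduced expression of $w$. Indeed, $g_w$ is obtained
from $g\circ w^{-1}$ in two steps. The first is a product of commuting scalar
convolutions, one for each separating hyperplane, and it depends only on $w$. The
second is a product of differential operators with constant matrix coefficients. It is
unchanged by braid moves, because of the Yang--Baxter equation
$$(P_aX+c)\big(P_{a+1}(X+Y)+c\big)(P_aY+c)=(P_{a+1}Y+c)\big(P_a(X+Y)+c\big)(P_{a+1}X+c).$$
It is also compatible with $\Omega$, which shifts the index $a$.

By (\ref{cone}), the distance from a point $x'\in\cA$ to ${\rm supp}\,g_w$ is at least
its distance to $w({\rm supp}\,g)$. So the sum $\mathcal Eg=\sum_wg_w$ is locally finite,
and it equals $\tilde g$ on $\cA$. It is $\Omega$-invariant, and $\mathcal E$ commutes
with $h(-i\p)$.

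To get (\ref{refl}) we need, for all $w$ and $a$,
\begin{equation}\label{pair}
(d_a-c)\,g_{s_aw}=(P_ad_a+c)\,s_ag_w .
\end{equation}
If $s_aw$ is longer than $w$, this is (\ref{rec}). Otherwise (\ref{pair}) holds with $w$
and $s_aw$ exchanged. Applying $s_a$ to that identity gives
$$(d_a+c)\,s_ag_w=(P_ad_a-c)\,g_{s_aw}.$$
Now apply $P_ad_a+c$. We find that $d_a+c$ kills the difference of the two sides of
(\ref{pair}). The support of this difference lies in the $s_a$-image of
$w({\rm supp}\,g)+K_w$, so it contains no line. Hence the difference is zero.
$\blacksquare$

\medskip
Let $f_t$ solve the free wave equation on $\R^N$ with $f_0=\mathcal Eg$ and
$\dot f_0=0$. It is the convolution of $\mathcal Eg$ with a rotation invariant
distribution of compact support. Therefore $f_t$ is smooth and reflecting. Its
restriction to $\cA$ lies in the domain of $H$ and satisfies $\ddot f_t=-Hf_t$.
Projecting on the eigenvectors of $H$, we get
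$$f_t|_{\cA}=\cos(t\sqrt H)\,\tilde g .$$

Write $h$ for the operator $h(-i\p)$. It commutes with $\mathcal E$ and with the
convolution. So for $g,g'\in C_c^\infty(\cA;M)$, integration by parts gives
$$\big\langle\cos(t\sqrt H)\,h\tilde g,\ \tilde g'\big\rangle
=\big\langle\cos(t\sqrt H)\,\tilde g,\ h\tilde g'\big\rangle .$$
Let $\Pi_E$ be the projector on the eigenspace of $H$ with energy $E$. Both sides are
absolutely convergent series in the functions $\cos(t\sqrt E)$, and only finitely many
$E$ are negative. The coefficients of such a series are unique. Hence
\begin{equation}\label{proj}
\langle\Pi_E\,h\tilde g,\ \tilde g'\rangle=\langle\Pi_E\,\tilde g,\ h\tilde g'\rangle .
\end{equation}
This says that $h\,\Pi_E\tilde g=\Pi_E\,h\tilde g$ inside $\cA$.

The eigenspace is finite-dimensional and the $\tilde g$ are dense. So every element of
the eigenspace has the form $\Pi_E\tilde g$, and $h$ preserves the eigenspace. Finally,
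(\ref{proj}) gives
$$\langle h\,\Pi_E\tilde g,\ \Pi_E\tilde g'\rangle
=\langle\Pi_E\,h\tilde g,\ \tilde g'\rangle
=\langle\Pi_E\tilde g,\ \Pi_E\,h\tilde g'\rangle
=\langle\Pi_E\tilde g,\ h\,\Pi_E\tilde g'\rangle .$$
This proves the Proposition. $\blacksquare$

\end{document}
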